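\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Ta}{\mathit{Ta}}
\newcommand{\Ra}{\mathit{Ra}}
\newcommand{\Pm}{\mathit{Pm}}
\renewcommand{\Pr}{\mathit{Pr}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\PP}{\mathbb P}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title{Stable reversing dynamos driven by thermal convection}
\author{Claude}
\date{Autonomous unpublished manuscript}

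\begin{document}
\maketitle

\begin{abstract}
We prove that thermal convection can generate a magnetic field and sustain it for all
time. We work with the full three-dimensional Boussinesq equations of
magnetohydrodynamics in a rotating plane layer, heated uniformly from below, with no
stirring force and no imposed field. For every Prandtl number at least one, all large
Taylor numbers $\Ta$, and magnetic Prandtl numbers equal to a small multiple of
$\Ta^{1/6}$, we construct time-periodic solutions whose field changes sign every half
period. Under vertical-field boundary conditions these solutions are exponentially
orbitally stable, and they can be reached from arbitrarily weak seed fields. We also
prove existence for the perfectly conducting plates of Childress and Soward. The proof
uses a centre manifold, uniform in the rotation rate, which carries one slow convective
variable together with the critical magnetic mode. No computer assistance is needed.
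\end{abstract}

\section{Introduction}

The magnetic fields of the Earth and the Sun are attributed to the motion of an
electrically conducting fluid, following a suggestion of Larmor \cite{Larmor}. In the
accepted picture, buoyancy drives convection, rotation makes the flow helical, and
induction amplifies a seed field until the Lorentz force stops its growth. The
\emph{convective dynamo problem} is to show that the equations of motion have solutions
which behave in this way.

Most rigorous work concerns the \emph{kinematic} problem, in which the velocity $u$ in
the induction equation
\begin{equation}\label{eq:kin}
 \partial_tB=\nabla\times(u\times B)+\eta\Delta B,\qquad \nabla\cdot B=0,
\end{equation}
is prescribed. Cowling \cite{Cowling} excluded axisymmetric fields, and the first
working dynamos were found in 1958 by Backus \cite{Backus} and Herzenberg \cite{Herz}.
Roberts \cite{Roberts} treated spatially periodic flows, which amplify large-scale
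fields through the $\alpha$-effect; see \cite{CZSV} for a recent use of this mechanism.

For the coupled equations of magnetohydrodynamics (MHD), G\'erard-Varet \cite{GV},
G\'erard-Varet and Rousset \cite{GVR}, and Bouya \cite{Bouya} proved that suitably
forced flows are nonlinearly unstable to magnetic perturbations. These results start
from a flow of one's choice and describe the initial growth of the field. Without a
magnetic field, more is known about long-time behaviour. Vakulenko \cite{Vak} obtained
complicated Boussinesq dynamics by designing the heat sources, and Cadiot \cite{Cadiot}
recently gave a computer-assisted proof of chaos in Kolmogorov flow.

The classical model of a convective dynamo was introduced in 1972 by Childress and
Soward \cite{CS}. It is a rapidly rotating plane layer heated from below. In 1974,
Soward \cite{Soward} derived mean-field equations for this model by formal asymptotics
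and found oscillatory dynamos in them; further asymptotic models are given in
\cite{Calkins}. Direct simulations have since produced convective dynamos in spherical
shells \cite{GR} and in plane layers \cite{JR,SH}.

To our knowledge, there has been no proof that the underlying partial differential
equations have a convectively driven solution whose field does not decay. There are two
obstacles. First, the flow cannot be chosen, since it must itself solve the convection
problem. Secondly, a growing mode of \eqref{eq:kin} is not enough, since the Lorentz
force may destroy the flow which feeds the field. This danger is real in the rotating
layer: the mean-field dynamo needs two families of rolls, and at leading order nothing
in the convection keeps the two in balance.

Our main result, Theorem~\ref{thm:main}, gives such solutions and shows that they can
be stable. The strategy comes from the work of Avitabile, Desroches, Veltz and
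Wechselberger \cite{ADVW} on canards and delayed bifurcations. At a point where an
infinite-dimensional fast subsystem loses normal hyperbolicity, they adjoin the slow
variables to the critical modes and reduce the full system to a centre manifold. Here
the slow variable is the imbalance between the two families of rolls, and the loss of
hyperbolicity is the onset of dynamo action. The steps are as follows.
\begin{enumerate}
\item We prove a centre-manifold theorem whose constants do not depend on the fastest
time scales. This is needed because, unlike in \cite{ADVW}, our linear operator depends
singularly on the small parameter.
\item We compute the normal form of a mean-field system at its Hopf bifurcation. Two
signs decide whether the field saturates and whether it keeps the rolls in balance.
\item We find variables in which the MHD equations are a small perturbation of this
mean-field system, supplemented by stable linear equations.
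\item We determine the two signs by elementary estimates on a continued fraction.
\end{enumerate}
The physical mechanism is due to Childress and Soward, and our mean-field system is a
variant of the one in \cite{Soward}. The use of continued fractions in hydrodynamic
stability goes back to Meshalkin and Sinai \cite{MS}.

Section~\ref{sec:model} states the problem and the theorem, and
Section~\ref{sec:setup} fixes the notation. Steps 1 and 2 occupy
Sections~\ref{sec:cm} and~\ref{sec:hopf}. Section~\ref{sec:app} contains steps 3 and 4
and the proof of the theorem. Section~\ref{sec:concl} discusses what remains open.

\section{Dynamos in a rotating layer}\label{sec:model}

Consider the layer $0<z<1$, with period $2\pi\ell$ in both horizontal directions. In
viscous units, the velocity $u$, the deviation $\theta$ from the conductive temperature
profile, and the magnetic field $B$ satisfy
\begin{equation}\label{eq:mhd}
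\begin{aligned}
 \partial_tu+u\cdot\nabla u+\sqrt{\Ta}\,e_3\times u+\nabla p
   &=\Delta u+\sqrt{\Ra}\,\theta e_3+B\cdot\nabla B,\\
 \Pr(\partial_t\theta+u\cdot\nabla\theta)&=\Delta\theta+\sqrt{\Ra}\,u_3,\\
 \partial_tB-\nabla\times(u\times B)&=\Pm^{-1}\Delta B,
 \qquad \nabla\cdot u=\nabla\cdot B=0.
\end{aligned}
\end{equation}
The parameters are the Taylor, Rayleigh, Prandtl and magnetic Prandtl numbers. The
plates $z=0,1$ are stress-free and isothermal, so that
$u_3=\partial_zu_1=\partial_zu_2=\theta=0$ there. For the field we impose either the
vertical-field (pseudo-vacuum) conditions or those of a perfect conductor:
\[
 \text{(V)}\quad B_1=B_2=0,\qquad\qquad
 \text{(C)}\quad B_3=\partial_zB_1=\partial_zB_2=0.
\]
We extend all fields by reflection to $2$-periodic functions of $z$. The components
which vanish on the plates are odd, and the others are even. We require the extended
$u$ and $B$ to have zero mean, a condition preserved by \eqref{eq:mhd}. Thus there is
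no net momentum and no trapped magnetic flux, and $B$ would decay exponentially in a
fluid at rest.

In the parameter range below, convection sets in at \cite{Chandra}
\[
 \Ra_c=\ell^2\big((\ell^{-2}+\pi^2)^3+\pi^2\Ta\big).
\]
Throughout the paper, $\tau=3$ in case (V) and $\tau=2$ in case (C).

\begin{theorem}[Convective dynamo]\label{thm:main}
Let $\Pr\ge1$. For every sufficiently small $\delta>0$ there are $\ell_0>0$, $C\ge1$ and
a nonempty open interval $\mathcal J\subset(0,\infty)$ such that the following holds
whenever
\begin{equation}\label{eq:param}
 0<\ell<\ell_0,\qquad \Ta=\frac{\tau}{\pi^2\ell^6},\qquad \Pm=\frac\delta\ell,\qquad
 \varrho:=\Pm\big(\sqrt{\Ra}-\sqrt{\Ra_c}\big)\in\mathcal J.
\end{equation}
\begin{itemize}
\item[(i)] In both cases (V) and (C), system \eqref{eq:mhd} has a smooth solution of
period $T\in[\Pm/C,C\,\Pm]$ such that
\[
 (u,\theta,B)(t+T/2)=(u,\theta,-B)(t),\qquad
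 C^{-1}\le\Pm\,\|\mean B(t)\|_{L^2(0,1)}\le C
\]
for all $t$, where $\mean B$ is the horizontal average of $B$.
\item[(ii)] In case (V) this solution is orbitally stable modulo horizontal
translations. Every solution which starts sufficiently close to it in $H^2$ is global,
and converges exponentially in $H^2$ to one of its translates in time and in the
horizontal variables.
\item[(iii)] In case (V) there is a solution which tends to a steady convective flow
with $B=0$ as $t\to-\infty$, and to the periodic orbit as $t\to+\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
No symmetry is imposed on the perturbations in (ii). By (ii) and (iii), the basin of
the dynamo contains open sets of data with arbitrarily small magnetic field. The value
$\tau=2$ gives asymptotically the critical wave number of the infinite layer, and
$\tau=3$ gives cells about $7\%$ wider. The orbit which we find in case (C) is
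subcritical and unstable.
\end{remark}

\section{General setup}\label{sec:setup}

\subsection{Notation}
We put $\eps=\ell^{1/2}$ and use the coordinates $\xi=(x_1,x_2)/\ell$ and $z$ on the
torus $\mathbb T=(\R/2\pi\mathbb Z)^2\times\R/2\mathbb Z$. The spaces $H^s$ refer to
these coordinates, so that $H^2$ is an algebra with constants independent of $\eps$. We
write $\mean f$ for the average in $\xi$, $f^\sharp=f-\mean f$ for the fluctuating
part, and $(f,g)$ for the average of $f\cdot g$ over $\mathbb T$. The subscript
$\parallel$ marks the horizontal part of a vector. We set
\[
 \nabla_\eps=(\partial_1,\partial_2,\eps^2\partial_z),\qquad
 \Delta_\eps=\nabla_\eps\cdot\nabla_\eps,\qquad \partial_j=\partial_{\xi_j}.
\]
The operator $\Lambda$ multiplies $e^{i(k\cdot\xi+m\pi z)}$ by
$K=(|k|^2+\eps^4\pi^2m^2)^{1/2}$ if $k\ne0$, and by $\pi|m|$ if $k=0$. On functions of
zero mean, $\Lambda^{-1}$ and $\Lambda^{-1}\nabla_\eps$ are bounded uniformly in
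$\eps\le1$. So is $\Lambda^{-1}\partial_z$ on functions of $z$ alone.

\subsection{Systems with several fast time scales}
Let $Y$ be a Hilbert space and $Y'$ a Banach space. We study equations for
$(v,y)\in\R^n\times Y$ in the form
\begin{equation}\label{eq:abs}
 \dot v=L_cv+F_c(v,y),\qquad
 y(t)=E(t)y(0)+\int_0^t\mathcal K(t-t')F_s(v(t'),y(t'))\,dt'.
\end{equation}
Here $E$ is a strongly continuous semigroup on $Y$. The bounded operators
$\mathcal K(t)\colon Y'\to Y$ are strongly continuous in $t>0$ and satisfy
$\mathcal K(t+t')=E(t)\mathcal K(t')$. As in \cite{ADVW}, the critical modes and the
slow variables are both treated as centre variables. They make up $v$, together with
the parameters.

A typical block of the second equation is
\begin{equation}\label{eq:block}
 \eps^{j}\dot y=\mathcal Ay+\Lambda^{3/2}F_s,\qquad
 \|\Lambda^{a}e^{t\mathcal A}\|\le Ct^{-a/2}e^{-c_0t}\quad(a=0,\tfrac32),
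\end{equation}
with $j\ge0$ and $c_0>0$. In this case $E(t)=\exp(\eps^{-j}t\mathcal A)$ and
$\mathcal K(t)=\eps^{-j}\Lambda^{3/2}E(t)$. For $0<\alpha<c_0$ and $\eps\le1$, a change
of variable gives
\begin{equation}\label{eq:L1}
 \int_0^\infty e^{\alpha t}\|\mathcal K(t)\|\,dt
 \le C\int_0^\infty t^{-3/4}e^{-(c_0-\alpha)t}\,dt,
\end{equation}
and the right-hand side does not depend on $\eps$.

\section{Centre manifold reduction}\label{sec:cm}

\subsection{Preliminary hypotheses}
Fix $M,\alpha>0$.

\begin{hypothesis}[Nonlinearity]\label{hyp:F}
The map $F=(F_c,F_s)$ has $C^7$ norm at most $M$ on the unit ball of $\R^n\times Y$,
and $F(0)=0$, $DF(0)=0$.
\end{hypothesis}

\begin{hypothesis}[Linear part]\label{hyp:L}
The spectrum of $L_c$ is purely imaginary, $\|E(t)\|\le Me^{-\alpha t}$, and
$\int_0^\infty e^{\alpha t}\|\mathcal K(t)\|\,dt\le M$.
\end{hypothesis}

By \emph{truncation at radius $r$} we mean multiplication of $F$ by a fixed smooth
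function of $(|v|^2+\|y\|^2)/r^2$, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$.

\subsection{A uniform centre manifold}
The construction below is the standard one \cite{VvG,VI}. We go through it to record
what the constants depend on.

\begin{theorem}[Uniform reduction]\label{thm:cm}
Assume Hypotheses~\ref{hyp:F} and~\ref{hyp:L}. There are $r,M'>0$, depending only on
$L_c,M,\alpha$, such that \eqref{eq:abs}, truncated at radius $r$, has the following
properties.
\begin{itemize}
\item[(i)] There is $\Psi\colon\R^n\to Y$ with $\|\Psi\|_{C^6}\le M'$, $\Psi(0)=0$ and
$D\Psi(0)=0$, whose graph is invariant and contains all solutions bounded on $\R$.
\item[(ii)] For every solution $(v,y)$ there is a solution on the graph whose distance
from it is at most $M'e^{-\alpha t}\|y(0)-\Psi(v(0))\|$ for $t\ge0$.
\item[(iii)] $\Psi$ is equivariant under every symmetry of \eqref{eq:abs} which acts by
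linear isometries on $\R^n$ and on $Y$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: the graph.} The truncated $F$ has Lipschitz constant $O(r)$, and its
$C^7$ norm is bounded in terms of $M$ and $r$. Let $C_\eta$ be the space of continuous
$X\colon\R\to\R^n\times Y$ with $\sup e^{-\eta|t|}\|X(t)\|<\infty$. The operator
\[
 \mathcal G(f_c,f_s)(t)=\Big(\int_0^te^{(t-t')L_c}f_c(t')\,dt',\
 \int_{-\infty}^t\mathcal K(t-t')f_s(t')\,dt'\Big)
\]
is bounded in these weighted norms, for $\eta\in[\alpha/7,\alpha]$, by a constant
depending only on $L_c,M,\alpha$. Choose $r$ so that $\mathcal G\circ F$ has Lipschitz
constant at most $1/2$ for all such $\eta$. Then
\[
 X=(e^{tL_c}v,0)+\mathcal GF(X)
\]
has a unique solution $X_v$, the same for all such $\eta$. The $X_v$ are exactly the
solutions of the truncated system which belong to $C_\alpha$. Let $\Psi(v)$ be the
$y$-component of $X_v(0)$. Uniqueness gives invariance, $\Psi(0)=0$, and (iii).

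By the theorem on contractions in a scale of Banach spaces \cite{VvG}, as used in
\cite[Theorem 2]{VI}, the map $v\mapsto X_v\in C_\alpha$ is $C^6$, and its derivatives
solve the formally differentiated equations. The equation for the $j$th derivative is
linear in $C_{j\alpha/7}$. Its operator $\mathrm{id}-\mathcal GDF(X_v)$ has an inverse
of norm at most $2$, and its right-hand side involves only lower derivatives. Induction
on $j$ gives the bound in (i), and the case $j=1$ gives $D\Psi(0)=0$.

\emph{Step 2: attraction.} Let $X$ be the given solution for $t\ge0$, extended by
$X_{v(0)}$ for $t<0$, and put $y_0=y(0)-\Psi(v(0))$. We solve
\[
\begin{aligned}
 V_c(t)&=-\int_t^\infty e^{(t-t')L_c}\big[F_c(X+V)-F_c(X)\big](t')\,dt',\\
 V_s(t)&=-\mathbf 1_{t\ge0}E(t)y_0
   +\int_{-\infty}^t\mathcal K(t-t')\big[F_s(X+V)-F_s(X)\big](t')\,dt'
\end{aligned}
\]
for $V=(V_c,V_s)$, continuous except for a jump at $0$, in the norm
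$\sup_{t\in\R}e^{\alpha t}\|V(t)\|$. After reducing $r$, this is a contraction with
constant $1/2$, and its fixed point has norm at most $2M\|y_0\|$. The jumps of $X$ and
$V$ cancel, and $X+V$ is a solution in $C_\alpha$. It therefore lies on the graph.
\end{proof}

\section{Reduction around the onset of dynamo action}\label{sec:hopf}

\subsection{The mean-field system}
We shall see in Section~\ref{sec:app} that \eqref{eq:mhd} is governed, as $\eps\to0$,
by two roll amplitudes $A_1,A_2>0$ and a mean field $h=(h_1,h_2)(z)$, which obey
\begin{equation}\label{eq:mf}
\begin{aligned}
 \dot A_j&=A_j\Big(\sigma-\nu|A|^2-\frac2\Gamma\int_0^1\varpi h_j^2\,dz\Big),
 \qquad \varpi(z)=\sin^2\pi z-\tau\cos^2\pi z,\\
 \dot h_1&=\partial_z^2h_1+\tfrac12\sqrt\tau A_2^2\,\partial_z(h_2\sin2\pi z),\\
 \dot h_2&=\partial_z^2h_2-\tfrac12\sqrt\tau A_1^2\,\partial_z(h_1\sin2\pi z).
\end{aligned}
\end{equation}
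Here $\sigma,\nu,\Gamma>0$. The function $h\in H^{5/2}$ is odd in case (V), and even
with zero mean in case (C). We introduce $s,d\in\R$ and a complex function $Z$ by
\[
 A_{1}=\sqrt{\frac\sigma{2\nu}}\,e^{s+d},\qquad
 A_{2}=\sqrt{\frac\sigma{2\nu}}\,e^{s-d},\qquad
 Z=\Gamma^{-1/2}\big(e^{s+d}h_1-ie^{s-d}h_2\big),
\]
and use $\beta_0=\sqrt\tau\,\sigma/(8\pi\nu)$ as the parameter in place of $\sigma$.
With $I=\int_0^1\varpi|Z|^2dz$ and $J=\re\int_0^1\varpi Z^2dz$, system \eqref{eq:mf}
becomes
\begin{equation}\label{eq:sdZ}
\begin{aligned}
 \dot s&=\sigma(1-e^{2s}\cosh2d)-e^{-2s}(I\cosh2d-J\sinh2d),\\
 \dot d&=e^{-2s}(I\sinh2d-J\cosh2d),\\
 \dot Z&=\pi^2L_{\beta_0e^{2s}}Z+\dot sZ+\dot d\,\bar Z,
\end{aligned}
\end{equation}
where
\[
 L_\beta Z=\pi^{-2}\partial_z^2Z+2i\beta\pi^{-1}\partial_z(Z\sin2\pi z).
\]
The imbalance $d$ is a slow variable: it is frozen when $Z=0$. The system is
equivariant under $(s,d,Z)\mapsto(s,-d,-iZ)$, which represents a quarter turn about the
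vertical axis.

\begin{hypothesis}[Hopf bifurcation]\label{hyp:H}
There is $\beta_*>1$ with the following properties.
\begin{itemize}
\item[(i)] $L_{\beta_*}$ has an algebraically simple eigenvalue in
$i\R\setminus\{0\}$, whose continuation $\lambda(\beta)$ satisfies
$\re\lambda'(\beta_*)>0$. All its other eigenvalues have negative real part.
\item[(ii)] Let $Z_*$ be the eigenfunction, and $\kappa Z_*$ the spectral projection of
$\bar Z_*$. The numbers $I_*=\int_0^1\varpi|Z_*|^2dz$ and $J_*=\int_0^1\varpi Z_*^2dz$
satisfy $I_*<0$ and $\re(\kappa J_*)\ne0$.
\end{itemize}
\end{hypothesis}

The operator $L_{\beta_*}$ is a first-order perturbation of $\pi^{-2}\partial_z^2$ with
smooth coefficients. It is therefore sectorial, with compact resolvent, on each $H^s$.
By (i), on the spectral complement of $Z_*$ its semigroup decays exponentially and has
norm at most $Ct^{-3/4}e^{-c_0t}$ from $H^1$ to $H^{5/2}$. Write $cZ_*$ for the
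projection of $Z$. Theorem~\ref{thm:cm} applies to \eqref{eq:sdZ} with
$v=(d,c,\beta_0-\beta_*)$ and $y=(s,Z-cZ_*)$. It yields a reduced vector field
$f_0(d,c;\beta_0)$ on $\R\times\mathbb C$, equivariant under $(d,c)\mapsto(-d,-ic)$.

\subsection{Normal form and periodic orbits}
Put $\mu+i\omega=\pi^2\lambda(\beta_0)$, so that $\mu$ is comparable to
$\beta_0-\beta_*$. Set $q=2\pi^2\beta_*\lambda'(\beta_*)$,
$\sigma_*=8\pi\nu\beta_*/\sqrt\tau$ and
\begin{equation}\label{eq:g}
 g=\frac12\re(\kappa J_*)+\frac{I_*\re q}{2\sigma_*}.
\end{equation}

\begin{lemma}[Normal form]\label{lem:nf}
Assume Hypothesis~\ref{hyp:H}. After a near-identity polynomial change of variables,
followed by the substitution $c=|\mu|^{1/2}\rho e^{i\phi}$, $d=|\mu|^{1/2}D$, the field
$f_0$ reads
\begin{equation}\label{eq:nf}
\begin{aligned}
 \dot\rho&=|\mu|\,\rho\,\big(\sgn\mu-g\rho^2-D^2\re q+O(|\mu|^{1/2})\big),\\
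 \dot D&=|\mu|\,\rho^2\big(2I_*D+O(|\mu|^{1/2})\big),\qquad
 \dot\phi=\omega+O(\mu).
\end{aligned}
\end{equation}
The estimates are uniform for bounded $(\rho,D)$, and hold in $C^1$ away from $\rho=0$.
\end{lemma}

\begin{proof}
Write $O_j$ for terms of order $j$ in $(d,c)$, and first let $\mu=0$. On the centre
manifold, the first equation of \eqref{eq:sdZ} gives
\[
 s=-d^2-\frac{I_*|c|^2}{2\sigma_*}+O_3,\qquad \dot s=O_3.
\]
Since also $\dot d=O_2$, the nonlinear terms in the third equation are $O_3$, and hence
$Z=cZ_*+O_3$. For small $\mu$ we therefore have
\[
\begin{aligned}
 \dot d&=-\re(J_*c^2)+2I_*|c|^2d+O_4+\mu O_2,\\
 \dot c&=(\mu+i\omega)c-q\Big(d^2+\frac{I_*|c|^2}{2\sigma_*}\Big)c
   -\frac\kappa2\big(J_*|c|^2c+\bar J_*\bar c^3\big)+O_4+\mu O_2.
\end{aligned}
\]
Taking $d+\re(J_*c^2/(2i\omega))$ as the new $d$ removes the quadratic term and leaves
the cubic terms unchanged. Adding a multiple of $\bar c^3$ to $c$ removes the
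nonresonant term $\bar c^3$.

The equilibria $Z=0$, $e^{2s}\cosh2d=1$ lie on the centre manifold, so the vector field
vanishes on $c=0$. It is also equivariant under $c\mapsto-c$. Both changes of variables
preserve these facts. Thus the remainder in $\dot d$ carries a factor $|c|^2$, and the
one in $\dot c$ a factor $|c|$. Rescaling gives \eqref{eq:nf}.
\end{proof}

\begin{lemma}[Periodic orbits]\label{lem:orbit}
Assume Hypothesis~\ref{hyp:H}, and fix $\beta_0$ sufficiently close to $\beta_*$ with
$\mu g>0$. Let $f$ be an equivariant vector field sufficiently $C^1$-close to
$f_0(\cdot\,;\beta_0)$. Then $f$ has a hyperbolic periodic orbit, within
$O(|\mu|^{1/2})$ of the origin, on which $c\ne0$ and on which $c\mapsto-c$ acts as a
shift by half a period. It is attracting if and only if $g>0$. In that case an orbit,
also within $O(|\mu|^{1/2})$ of the origin, connects the origin to it.
\end{lemma}

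\begin{proof}
First take $f=f_0$, and put $\rho_0=|g|^{-1/2}$. Near $(\rho_0,0)$, the return map of
\eqref{eq:nf} to $\phi=0$ is
\[
 \mathrm{id}+\frac{2\pi|\mu|}{|\omega|}\big(\mathcal X+O(|\mu|^{1/2})\big),\qquad
 \mathcal X=\big(\rho(\sgn\mu-g\rho^2-D^2\re q),\ 2I_*\rho^2D\big).
\]
The point $(\rho_0,0)$ is a zero of $\mathcal X$, with eigenvalues $-2\sgn g$ and
$2I_*\rho_0^2<0$. Hence the return map has a unique fixed point in a neighbourhood
$\mathcal U$ of $(\rho_0,0)$ which does not depend on $\mu$. This point is hyperbolic.
It is a saddle if $g<0$, and it attracts $\mathcal U$ if $g>0$. By uniqueness, the
periodic orbit is invariant under $c\mapsto-c$.

Let $g>0$, and fix a small $D_0>0$. For small $\mu$, \eqref{eq:nf} shows that the set
$\{0<\rho\le2\rho_0,\ |D|\le D_0\}$ is forward invariant, and that every orbit in it
enters $\mathcal U$ and stays there. This set contains the punctured local unstable
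manifold of the origin, whose eigenvalues are $\mu\pm i\omega$ and $0$.

Now perturb $f_0$. The hyperbolic orbit persists and is locally unique, so it is still
invariant under $c\mapsto-c$. This involution has no fixed point on the orbit and
commutes with the flow, so it is the half-period shift. The origin remains an
equilibrium by equivariance. Its local strong unstable manifold depends continuously on
the vector field \cite{HPS}. It therefore still meets the basin of the periodic orbit.
\end{proof}

\section{Application to the rotating layer}\label{sec:app}

From now on $\Pr\ge1$ and $\delta>0$ are fixed, $\Ta$ and $\Pm$ are given by
\eqref{eq:param}, and $\varrho$ lies in a compact subset of $(0,\infty)$. Constants may
depend on these data, but not on $\eps$.

\subsection{Preparatory results}
We measure time in units of $\Pm$, and set $(u,\theta)=(\eps\Pm)^{-1}W$ with
$W=(U,\Theta)$, and $B=\Pm^{-1}b$. Let $\PP$ be the Leray projector associated with
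$\nabla_\eps$, acting as the identity on temperatures. Then \eqref{eq:mhd} becomes
\begin{equation}\label{eq:scaled}
\begin{aligned}
 \partial_tW&=\delta\eps^{-6}\cL W+\varrho\cM W-\eps^{-3}\PP(U\cdot\nabla_\eps W)
   +\eps^{-1}\PP(b\cdot\nabla_\eps b,0),\\
 \partial_tb&=\eps^{-4}\Delta_\eps b+\eps^{-3}\nabla_\eps\times(U\times b),
\end{aligned}
\end{equation}
where $\cM W=\PP(\Theta e_3,U_3/\Pr)$ and
\[
 \cL W=\PP\Big(\Delta_\eps U-\frac{\sqrt\tau}{\pi\eps^2}\,e_3\times U,\
   \frac{\Delta_\eps\Theta}{\Pr}\Big)+r_\eps\cM W,\qquad
 r_\eps^2=(1+\pi^2\eps^4)^3+\tau.
\]
We put $r_0=\sqrt{1+\tau}$, $\Gamma=1-\tau+\Pr(1+\tau)>0$ and $e_j^\perp=e_3\times e_j$.

\begin{lemma}\label{lem:lin}
For small $\eps$, the kernel of $\cL$ on fluctuating fields has a basis
$\varphi_j,\partial_j\varphi_j$, $j=1,2$, with spectral projector
$\Pi f=\sum_j[(\varphi_j^*,f)\varphi_j+(\partial_j\varphi_j^*,f)\partial_j\varphi_j]$.
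The functions $\varphi_j,\varphi_j^*$ contain only the modes $k=\pm e_j$, $m=\pm1$. Up
to $O(\eps^2)$ they equal
\[
\begin{aligned}
 \varphi_j^0&=\big(\sqrt\tau\sin\xi_j\cos\pi z\,e_j^\perp+\cos\xi_j\sin\pi z\,e_3,\
   r_0\cos\xi_j\sin\pi z\big),\\
 \varphi_j^{*0}&=\tfrac4\Gamma\big(-\sqrt\tau\sin\xi_j\cos\pi z\,e_j^\perp
   +\cos\xi_j\sin\pi z\,e_3,\ \Pr\,r_0\cos\xi_j\sin\pi z\big).
\end{aligned}
\]
A quarter turn exchanges $\varphi_1$ and $\varphi_2$. On the fluctuating fields in
$\ker\Pi$, the operator $\cL$ satisfies the bounds in \eqref{eq:block} in $H^2$,
uniformly in $\eps$.
\end{lemma}

\begin{proof}
For a mode with $k\ne0$, expand the velocity in the orthonormal vectors
$(|k|e_3-\eps^2\pi m\,k/|k|)/K$ and $e_3\times k/|k|$. On these two components and
$\Theta$, the operator $\cL$ acts as
\[
 K^2\begin{pmatrix}-1&-\mathsf f&\mathsf g\\ \mathsf f&-1&0\\
   \mathsf g/\Pr&0&-1/\Pr\end{pmatrix},\qquad
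 \mathsf f=\frac{\sqrt\tau\,m}{K^3},\quad \mathsf g=\frac{r_\eps|k|}{K^3}\le r_\eps.
\]
If $m=0$, parity leaves only the second component, which decays at rate $K^2$.
Otherwise, consider the characteristic equation of the matrix without its factor $K^2$:
\[
 \Pr\lambda^3+(2\Pr+1)\lambda^2+\big(\Pr(1+\mathsf f^2)+2-\mathsf g^2\big)\lambda
 +(1+\mathsf f^2-\mathsf g^2)=0.
\]
Since $\Pr\ge1$, the Routh--Hurwitz criterion shows that all roots are stable if
$\mathsf g^2<1+\mathsf f^2$. In case of equality, $0$ is a simple root and the other
two are stable. Now
\[
 \frac{\mathsf g^2}{1+\mathsf f^2}=\frac{r_\eps^2|k|^2}{K^6+\tau m^2}.
\]
This equals $1$ for $|k|=|m|=1$. For all other modes with $m\neq0$ it is at most
$r_\eps^2/(4+\tau/2)\le4/5$. The right and left null vectors are
$(1,\mathsf f,\mathsf g)$ and $(1,-\mathsf f,\Pr\,\mathsf g)$. We normalise $\varphi_j$
to have vertical velocity $\cos\xi_j\sin\pi z$. This gives the stated formulas and the
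symmetry.

For bounded $\mathsf f$, exponential decay off the kernel is uniform by compactness.
For large $|\mathsf f|$, subtract $\mathsf g/(\Pr\,\mathsf f)$ times the second
component from the third. The matrix becomes block triangular up to $O(1/\mathsf f)$.
Its off-diagonal block is bounded, and its diagonal blocks are $-1/\Pr$ and the sum of
$-\mathrm{id}$ and a skew matrix. Decay is therefore uniform here too. Each mode is
thus bounded by $Ce^{-2c_0K^2t}$, which implies \eqref{eq:block}.
\end{proof}

For $A\in\R^2$ we write $\varphi_A=A_1\varphi_1+A_2\varphi_2=(U_A,\Theta_A)$, and use a
superscript $0$ for the limit $\eps=0$.

\begin{lemma}\label{lem:cancel}
We have $\mean{U_{A,3}U_{A,\parallel}}=0$. The trigonometric polynomial
$\PP(U_A\cdot\nabla_\eps\varphi_A)^\sharp$ is $O(\eps^2)$ and lies in $\ker\Pi$.
\end{lemma}

\begin{proof}
Invariance under a half turn makes $U_{A,3}$ even and $U_{A,\parallel}$ odd in $\xi$,
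which proves the first claim. The quadratic term has vertical wave numbers $0,\pm2$, so
it lies in $\ker\Pi$. On its finitely many modes with $k\ne0$, $\PP$ is smooth in
$\eps^2$. It remains to see that the term vanishes at $\eps=0$. With
$\psi=A_1\cos\xi_1+A_2\cos\xi_2$ we have
\[
 U^0_{A,\parallel}=-\sqrt\tau\cos\pi z\;e_3\times\nabla_\xi\psi,\qquad
 U^0_{A,3}=\psi\sin\pi z,\qquad \Theta_A^0=r_0U^0_{A,3}.
\]
Horizontal advection annihilates the last two functions. As $\Delta_\xi\psi=-\psi$, the
field $U^0_{A,\parallel}\cdot\nabla_\xi U^0_{A,\parallel}$ is a horizontal gradient,
which $\PP$ removes at $\eps=0$.
\end{proof}

\subsection{Choice of variables and function spaces}
We remove the translations by evaluating all fields at $\xi-\chi(t)$, with $\chi$
chosen so that $\Pi W^\sharp=\varphi_A$ and $A_1,A_2>0$. This adds
$\dot\chi\cdot\nabla_\xi$ of the unknown to each right-hand side in \eqref{eq:scaled}.
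Define
\[
 \vartheta_A=-\frac{\Pr\,r_0|A|^2}{8\pi\delta}\sin2\pi z,\qquad
 b^\circ(A,h)=\Lambda^{-2}\nabla_\eps\times(U_A\times h),
\]
and decompose
\begin{equation}\label{eq:dec}
\begin{aligned}
 W&=V+(\eps^3w_2,\ \eps\vartheta),& V&=\varphi_A+\eps^3w_1,&
   \vartheta&=\vartheta_A+w_3,\\
 b&=h+\eps\tilde b,& \tilde b&=b^\circ(A,h)+w_4.
\end{aligned}
\end{equation}
Here $V=(V_u,V_\theta)$ and $\tilde b$ are fluctuating, $\Pi w_1=0$, and $w_2,w_3,h$
depend only on $z$. The vectors $w_2$ and $h$ are horizontal, because they are
divergence-free with zero mean. We take
\[
 h\in H^{5/2},\qquad w=(w_1,w_2,w_3,w_4)\in H^2.
\]
For fixed $\eps$ this change of variables is invertible. Solutions are smooth for
$t>0$ by parabolic regularity, so the two formulations are equivalent.

\subsection{Checking Hypotheses~\ref{hyp:F} and~\ref{hyp:L}}
Below, $O(\cdot)$ for a function of $(A,h,w,\varrho)$ refers to bounded sets on which
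$A_1,A_2$ are bounded away from $0$. All such functions are polynomials in these
variables and in $1/A_j$, with coefficients depending on $\eps$. A bound by a power of
$\eps$ therefore also holds for their derivatives.

\begin{proposition}\label{prop:pert}
Set $\sigma=2r_0\varrho/\Gamma$ and $\nu=\Pr^2(1+\tau)/(8\Gamma\delta)$. In the variables
\eqref{eq:dec}, system \eqref{eq:scaled} takes the following form.
\begin{itemize}
\item[(i)] $(A,h)$ solves \eqref{eq:mf}, up to an error $O(\eps+\|w\|)$ in
$\R^2\times H^1$.
\item[(ii)] $\eps^{n_j}\dot w_j=\mathcal A_jw_j+\Lambda^{3/2}H_j$, where
$(n_1,\dots,n_4)=(6,2,2,4)$ and $H_j=O(\eps)$ in $H^2$. Each $\mathcal A_j$ satisfies
the bounds in \eqref{eq:block} uniformly in $\eps$.
\item[(iii)] $\dot\chi$ is an $O(1)$ function of $(A,h,w,\varrho)$.
\end{itemize}
\end{proposition}

\begin{proof}
All transport terms are $\nabla_\eps$-divergences of products. After applying
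$\Lambda^{-1}$, they are therefore uniformly bounded bilinear maps on $H^2$.

\emph{Step 1: the induced field.} On modes with $|k|=1$, the symbol of
$\Lambda^{-2}\nabla_\eps$ is bounded, and it differs from $(ik,0)$ by at most
$C\min(1,\eps^2|m|)\le C\eps|m|^{1/2}$. Hence $h\mapsto b^\circ(A,h)$ is uniformly
bounded on each $H^s$, and
\begin{equation}\label{eq:b0}
 \|b^\circ(A,h)-h\cdot\nabla_\xi U_A^0\|_{H^2}\le C\eps\|h\|_{H^{5/2}}.
\end{equation}

\emph{Step 2: the roll amplitudes.} The fluctuating part of the first equation in
\eqref{eq:scaled} is
$\partial_tV=\delta\eps^{-3}\cL w_1+\cN+\dot\chi\cdot\nabla_\xi V$, where
\[
\begin{aligned}
 \cN={}&\varrho\cM V-\eps^{-3}\PP(V_u\cdot\nabla_\eps V)^\sharp
   -\PP\big(w_2\cdot\nabla_\eps V+V_u\cdot\nabla_\eps(w_2,0)\big)
   -(0,V_3\partial_z\vartheta)\\
 &+\PP\big(h\cdot\nabla_\eps\tilde b+\tilde b\cdot\nabla_\eps h
   +\eps\tilde b\cdot\nabla_\eps\tilde b,\ 0\big)^\sharp.
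\end{aligned}
\]
Projection gives $\dot A_j=(\varphi_j^*,\cN)$ and
$A_j\dot\chi_j=-(\partial_j\varphi_j^*,\cN)$. The only singular part of $\cN$ is
$-\eps^{-3}\PP(U_A\cdot\nabla_\eps\varphi_A)^\sharp$, and it drops out by
Lemma~\ref{lem:cancel}. This proves (iii). Using \eqref{eq:b0}, we also obtain
\[
 \dot A_j=\Big(\varphi_j^{*0},\ \varrho\,(\Theta_A^0e_3,U^0_{A,3}/\Pr)
 +\big((h\cdot\nabla_\xi)^2U_A^0,\ -U^0_{A,3}\partial_z\vartheta_A\big)\Big)
 +O(\eps+\|w\|).
\]
The three contributions to the pairing are
\[
 \frac{2r_0\varrho}{\Gamma}A_j,\qquad
 -\frac2\Gamma A_j\int_0^1\varpi h_j^2\,dz,\qquad
 -\frac{2\Pr\,r_0}{\Gamma}A_j\int_0^1\sin^2\pi z\,\partial_z\vartheta_A\,dz
 =-\nu|A|^2A_j.
\]

\emph{Step 3: the mean field.} Since $w_2\times h$ is vertical, averaging the second
equation in \eqref{eq:scaled} gives
\[
 \dot h=\partial_z^2h+e_3\times\partial_z\mean{V_u\times\tilde b}.
\]
By \eqref{eq:b0}, the average equals, up to $O(\eps+\|w\|)$ in $H^2$,
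\[
 \mean{U_A^0\times(h\cdot\nabla_\xi U_A^0)}
 =-\tfrac12\sqrt\tau\,\sin2\pi z\;(A_1^2h_1,\ A_2^2h_2,\ 0).
\]
This completes (i). In particular $\dot A=O(1)$, and $\dot h=O(1)$ in $H^{1/2}$.

\emph{Step 4: the fast variables.} The remaining equations are
\[
\begin{aligned}
 \eps^6\dot w_1&=\delta\cL w_1+\eps^3(\mathrm{id}-\Pi)\cN
   +\eps^6\dot\chi\cdot\nabla_\xi w_1,\\
 \eps^2\dot w_2&=\delta\big(\partial_z^2w_2-\sqrt{\Ta}\,e_3\times w_2\big)
   -\eps^{-2}\partial_z\mean{V_3V_{u,\parallel}}
   +\eps^2\partial_z\mean{\tilde b_3\tilde b_\parallel},\\
 \eps^2\dot w_3&=\delta\Pr^{-1}\partial_z^2w_3
   +\big[\delta\Pr^{-1}\partial_z^2\vartheta_A-\partial_z\mean{V_3V_\theta}\big]
   -\eps^2\partial_t\vartheta_A,\\
 \eps^4\dot w_4&=\Delta_\eps w_4
   +\nabla_\eps\times\big(\eps^3w_{1,u}\times h+\eps U\times\tilde b\big)^\sharp
   +\eps^4\dot\chi\cdot\nabla_\xi\tilde b
   -\eps^4b^\circ(\dot A,h)-\eps^4b^\circ(A,\dot h).
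\end{aligned}
\]
The first term on each right-hand side defines $\mathcal A_j$. The bounds for
$\mathcal A_1$ come from Lemma~\ref{lem:lin}. The others are heat-semigroup bounds,
because the Coriolis term in $\mathcal A_2$ generates isometries which commute with
$\partial_z$. We estimate the remaining terms line by line.

In the first line, the singular part of $\cN$ contributes $O(\eps^2)$ by
Lemma~\ref{lem:cancel}. The temperature term is
$\eps^3V_3\partial_z\vartheta=\eps\nabla_\eps\cdot(V_u\vartheta)$, and the rest is
$O(\eps^3)$. In the second line, $\mean{V_3V_{u,\parallel}}=O(\eps^3)$ by
Lemma~\ref{lem:cancel}. In the third,
$\mean{V_3V_\theta}=\frac12r_0|A|^2\sin^2\pi z+O(\eps^2)$, so the bracket is
$O(\eps^2)$ in $H^1$ by the choice of $\vartheta_A$. In the fourth line only the last
term needs comment. It has $|k|=1$ and $\eps^2(1+|m|)\le CK$, whence
\[
 \eps^4\|\Lambda^{-3/2}b^\circ(A,\dot h)\|_{H^2}
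 \le C\eps\|b^\circ(A,\dot h)\|_{H^{1/2}}=O(\eps).\qedhere
\]
\end{proof}

Now put $w=\eps^{1/2}\hat w$ and pass from $(A,h)$ to $(s,d,Z)$. By
Proposition~\ref{prop:pert}, the MHD system is the member $\gamma=\eps^{1/4}$ of the
family
\begin{equation}\label{eq:family}
\begin{aligned}
 \frac{d}{dt}(s,d,Z)&=\mathcal F(s,d,Z;\beta_0)+\gamma^2G_\eps(s,d,Z,\hat w;\beta_0),\\
 \eps^{n_j}\frac{d}{dt}\hat w_j&=\mathcal A_j\hat w_j
   +\gamma^2\Lambda^{3/2}\hat H_{j,\eps}(s,d,Z,\hat w;\beta_0).
\end{aligned}
\end{equation}
Here $\mathcal F$ is the vector field \eqref{eq:sdZ}. The maps $G_\eps$ and
$\hat H_{j,\eps}$ take values in $\R^2\times H^1$ and $H^2$. They are bounded on
bounded sets, with all derivatives, uniformly in $\eps$. We regard $\gamma$ as an
independent parameter and set
\[
 v=(d,c,\beta_0-\beta_*,\gamma),\qquad y=(s,Z-cZ_*,\hat w).
\]
Given Hypothesis~\ref{hyp:H}(i), estimate \eqref{eq:L1} shows that \eqref{eq:family}
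satisfies Hypotheses~\ref{hyp:F} and~\ref{hyp:L}, with $L_c,M,\alpha$ independent of
$\eps$. The family is equivariant under the quarter turn and under $b\mapsto-b$, since
both \eqref{eq:scaled} and the system with $\gamma=0$ are.

\subsection{Checking Hypothesis~\ref{hyp:H}}

\begin{proposition}\label{prop:spec}
Hypothesis~\ref{hyp:H} holds in both cases, with $1.54<\beta_*<1.7$. Moreover,
$\re(\kappa J_*)>0$ in case (V) and $\re(\kappa J_*)<0$ in case (C).
\end{proposition}

\begin{proof}
Let $0\le\beta\le1.7$. Steps 1--5 concern case (V). Writing
$Z=\sum_{n\ge1}Z_n\sin n\pi z$ and $Z_n=i^{\lfloor n/2\rfloor}x_n$, the equation
$L_\beta Z=\lambda Z$ becomes
\begin{equation}\label{eq:rec}
 (\lambda+1+i\beta)x_1=\beta x_3,\qquad
 (\lambda+n^2)x_n=\beta n(x_{n-2}+x_{n+2})\quad(n\ge2),
\end{equation}
with $x_0=0$. Even and odd indices decouple. The matrix of $L_\beta$ is symmetric for
the bilinear form $\sum x_nx_n'/n$.

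\emph{Step 1: even indices.} Multiplying by $\bar x_n/n$ and summing over even $n$, we
find for a nonzero solution that
\[
 \re\lambda\sum\frac{|x_n|^2}n\le-(2-\beta)|x_2|^2-\sum_{n\ge4}(n-2\beta)|x_n|^2<0.
\]
These eigenvalues are stable. From now on all indices are odd.

\emph{Step 2: there is exactly one eigenvalue with odd indices in $\re\lambda\ge-1$.}
In this half-plane, $\beta n/|\lambda+n^2|$ is at most $0.64$ for $n=3$, and at most
$0.36$ for $n\ge5$. By contraction in $\ell^\infty$, for each $n\ge1$ the equations of
index greater than $n$ have a unique bounded solution with $x_n$ given. Thus
$x_{n+2}=p_nx_n$, where $p_n$ is analytic in $(\lambda,\beta)$, $np_n\to\beta$, and
\begin{equation}\label{eq:cf}
 p_{n-2}=\frac{\beta n}{\lambda+n^2-\beta np_n}\qquad(n\ge3).
\end{equation}
Since $0.3n^2\ge2+6.8n/(n+2)$ for $n\ge5$, downward induction gives $|p_n|\le2/(n+2)$
for $n\ge3$. We normalise $x_1=1$. Then $|x_5|^2\le0.16|p_1|^2$ and
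$|x_7|^2\le0.0131|p_1|^2$, and each further square is at most $0.05$ times the previous
one. With $N=\sum_{n\ge1}|x_n|^2/n$, it follows that
\begin{equation}\label{eq:sums}
\begin{gathered}
 \tfrac13|p_1|^2\le N-1\le0.37|p_1|^2,\qquad \sum_{n\ge3}|x_n|^2\le1.18|p_1|^2,\\
 \sum_{n\ge5}n|x_n|^2\le0.9|p_1|^2,\qquad
 \sum_{n\ge5}|x_n|^2(1+2|p_n|)\le0.28|p_1|^2.
\end{gathered}
\end{equation}
Moreover $p_1=3\beta/\mathcal E$, where $\mathcal E=\lambda+9-3\beta p_3$ has real part
at least $5.96$. Hence $\re p_1\ge0$ and $|p_1|\le0.86$.

Multiply the equations of index $n\ge3$ by $\bar x_n/n$ and sum. Do the same for their
$\lambda$-derivatives, with the multiplier $x_n/n$. This gives
\begin{equation}\label{eq:id}
 \beta\im p_1=-(N-1)\im\lambda,\qquad \beta\,\partial_\lambda p_1=1-S,\qquad
 S:=\sum_{n\ge1}\frac{x_n^2}n.
\end{equation}
The first equation in \eqref{eq:rec} says that $\lambda$ is a fixed point of
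$\lambda\mapsto-1-i\beta+\beta p_1$. This map preserves the half-plane, and its
derivative is bounded by $|S-1|\le N-1<1/3$. So there is a unique eigenvalue
$\lambda(\beta)$, and it depends smoothly on $\beta$. It is algebraically simple,
because the pairing $S$ of its left and right eigenvectors is nonzero. For $\beta>0$,
\eqref{eq:id} yields
\begin{equation}\label{eq:fp}
 \re\lambda=-1+\beta\re p_1,\qquad \im\lambda=-\beta/N,\qquad \im p_1=1-1/N.
\end{equation}

\emph{Step 3: the threshold.} Suppose that $\re\lambda(\beta)\le0$. Then
$|\lambda+\frac12|\le1.78$, so $\lambda+25-5\beta p_5$ lies in the disc of radius $4.21$
about $24.5$. Inverting this disc in \eqref{eq:cf} gives
\begin{equation}\label{eq:p3}
 |p_3-0.21\beta|\le0.037\beta.
\end{equation}
For $\beta=1.7$ this would imply $5.96\le\re\mathcal E\le7.51$ and
$|\im\mathcal E|\le2.03$. Then
\[
 \beta\re p_1\ge8.67\cdot\frac{7.51}{7.51^2+2.03^2}>1.07,
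\]
in contradiction with \eqref{eq:fp}. Thus $\re\lambda(1.7)>0$. Since $\lambda(0)=-1$,
there is $\beta_*<1.7$ with $\re\lambda(\beta_*)=0$, and $\lambda(\beta_*)\ne0$ by
\eqref{eq:fp}.

Fix $\beta=\beta_*$ and write $p_1=\mathsf x+i\mathsf y$. We have
$1/\beta=\mathsf x\le|p_1|\le3\beta/(9-1.2\beta)$. This forces $\beta>1.54$ and
$|p_1|^2\le0.54$. By \eqref{eq:sums} and \eqref{eq:fp}, $\mathsf y\le1/6$, and so
$|p_1|^2\le0.65^2+1/36<0.451$. Using \eqref{eq:sums} and \eqref{eq:fp} again, together
with \eqref{eq:p3}, we arrive at
\begin{equation}\label{eq:box}
\begin{gathered}
 0.58\le\mathsf x\le0.65,\qquad 0.1\le\mathsf y\le0.15,\qquad |p_1|^2\le0.445,\\
 |p_3-\tfrac13|\le0.087,\qquad |\im p_3|\le0.063.
\end{gathered}
\end{equation}
In particular $|S-1|\le N-1<1/6$, so $|\im S|<\frac15\re S$. Consequently, for
$\zeta\in\mathbb C$,
\begin{equation}\label{eq:sector}
 |\im\zeta|<5\re\zeta\quad\Longrightarrow\quad\re(\zeta/S)>0.
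\end{equation}

\emph{Step 4: transversality.} First-order perturbation theory gives
$\beta\lambda'=\lambda+\zeta/S$ with $\zeta=\sum nx_n^2$. By \eqref{eq:sums},
$|\zeta-1-3p_1^2|\le0.41$. Since $\re p_1^2>0$, we get $\re\zeta\ge0.59$ and
$|\im\zeta|\le1.75$. Hence $\re\lambda'(\beta_*)>0$ by \eqref{eq:sector}. This proves
part (i) of the hypothesis.

\emph{Step 5: the two signs.} Define
\[
 P_0=\sum|Z_n|^2,\quad Q_0=\sum|Z_n+Z_{n+2}|^2,\quad
 P=\sum Z_n^2,\quad Q=\sum(Z_n+Z_{n+2})^2.
\]
We have $Z_*\cos\pi z=\frac12\sum(Z_n+Z_{n+2})\sin(n+1)\pi z$ and
$\varpi=1-4\cos^2\pi z$. Therefore
\[
 I_*=\frac{P_0-Q_0}2,\qquad J_*=\frac{P-Q}2,\qquad
 \kappa S=\sum(-1)^{(n-1)/2}\frac{|x_n|^2}n\ge2-N>0.
\]
Since $Z_{n+2}=ip_nZ_n$, the bounds \eqref{eq:box} give
\[
 Q_0-P_0=-2\mathsf y+\sum_{n\ge3}|x_n|^2(1-2\im p_n)
 \ge0.87(\mathsf x^2+\mathsf y^2)-2\mathsf y>0.01.
\]
The minimum in the last step is at $(\mathsf x,\mathsf y)=(0.58,0.15)$. Thus $I_*<0$.
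The same identity gives $Q_0-P_0\le1.8\cdot1.18\cdot0.445<1$, so $Q_0<2P_0$. Likewise,
\[
 P-Q=-2ip_1+p_1^2(1+2ip_3)-\sum_{n\ge5}Z_n^2(1+2ip_n).
\]
This differs by at most $(0.174+0.28)\cdot0.445<0.203$ from
\[
 -2ip_1+p_1^2(1+\tfrac23i)
 =\big(2\mathsf y+\mathsf x^2-\mathsf y^2-\tfrac43\mathsf x\mathsf y\big)
 -i\big(2\mathsf x-2\mathsf x\mathsf y-\tfrac23(\mathsf x^2-\mathsf y^2)\big).
\]
Both brackets are monotone in each variable on the rectangle in \eqref{eq:box}. The
first is at least $0.449$, and the second lies in $[0,0.895]$. Hence $\re(P-Q)>0.24$
and $|\im(P-Q)|<1.1$. By \eqref{eq:sector}, $\re((P-Q)/S)>0$, that is,
$\re(\kappa J_*)>0$.

\emph{Step 6: case (C).} For a cosine series of zero mean, the even coefficients
satisfy the recurrence of Step 1. The map $Z(z)\mapsto\bar Z(z+\frac12)$ commutes with
$L_\beta$ and takes sine series with odd indices onto cosine series with odd indices
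(compare \cite{FP}). So part (i) holds, with eigenvalue $\bar\lambda(\beta)$, and
$\kappa$ is replaced by its conjugate. For $\tau=2$ the shifted weight is
$3\cos^2\pi z-2$. Hence
\[
 I_*=\tfrac38Q_0-P_0<0,\qquad \bar J_*=\tfrac38Q-P=-\tfrac38(P-Q)-\tfrac58P.
\]
Finally $|P-1|\le0.53$ by \eqref{eq:sums}, so $\re(P/S)>0$ by \eqref{eq:sector}.
Together with Step 5, this gives $\re(\kappa J_*)<0$.
\end{proof}

\begin{remark}
The interval for $\beta_*$ agrees with the numerical threshold, about $1.597$, found
for case (C) in \cite{Soward}. That value is not used in the proof.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:main}}
As $\delta\to0$ we have $\nu\to\infty$, and hence $\sigma_*\to\infty$. The numbers
$\kappa,I_*,J_*,q$ do not depend on $\delta$. By \eqref{eq:g} and
Proposition~\ref{prop:spec}, for all small $\delta$ we have $g>0$ in case (V) and $g<0$
in case (C). Fix such a $\delta$.

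Apply Theorem~\ref{thm:cm} to \eqref{eq:family}. We obtain a radius $r$ independent of
$\eps$, and graphs $\Psi_\eps$ and reduced fields $f_\eps(d,c;\beta_0,\gamma)$ whose
$C^6$ norms on the unit ball are bounded independently of $\eps$. At $\gamma=0$ the
variables $\hat w$ are unforced, so they vanish on the graph. The remaining fixed-point
problem is that of \eqref{eq:sdZ}, truncated at radius $r$. Thus
$f_\eps(\cdot\,;\beta_0,0)=f_0(\cdot\,;\beta_0)$, and
\[
 \|f_\eps(\cdot\,;\beta_0,\eps^{1/4})-f_0(\cdot\,;\beta_0)\|_{C^1}\le C\eps^{1/4}.
\]
The graphs converge at the same rate.

Choose $\beta_0$ as in Lemma~\ref{lem:orbit}, so close to $\beta_*$ that the orbits of
that lemma, lifted to the graph, lie in the ball of radius $r/2$. The lemma applies to
$f_\eps(\cdot\,;\beta_0',\eps^{1/4})$ for all $\beta_0'$ in an open interval about
$\beta_0$ and all small $\eps$. Since $\varrho$ is a fixed positive multiple of
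$\beta_0'$, this defines $\mathcal J$ and $\ell_0$. The truncation does not affect the
resulting orbits, so they solve \eqref{eq:scaled} in the moving frame.

The frame is in fact at rest. The composition of a half turn with $b\mapsto-b$ acts
trivially on $v$. By Theorem~\ref{thm:cm}(iii) it fixes every point of the graph. It
also changes the sign of $\dot\chi$, so $\dot\chi=0$ on the graph. The periodic orbit
therefore gives a periodic solution of \eqref{eq:mhd}. The symmetry $b\mapsto-b$ acts
as $c\mapsto-c$, hence as the half-period shift. The rescaled period and $|c|$ are
bounded above and below independently of $\eps$, and $\mean B=h/\Pm$. This proves (i).

In case (V), the origin of the reduced system is a steady state fixed by $b\mapsto-b$,
with $A_1=A_2>0$. It is thus a convective flow with $B=0$, and the connecting orbit of
Lemma~\ref{lem:orbit} proves (iii).

For (ii), fix $\eps$ and take data $H^2$-close to the periodic solution. After unit
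time the two solutions are close in $H^3$, hence in the variables $(v,y)$. By
Theorem~\ref{thm:cm}(ii), the solution of the truncated system with these data stays
close to a solution on the graph and approaches it exponentially. The latter starts
near the attracting hyperbolic orbit. It therefore stays near that orbit, and converges
to it exponentially with an asymptotic phase. Both solutions remain in the ball of
radius $r$, so the truncation is never active. Finally, $\dot\chi$ is Lipschitz and
vanishes on the graph, so $\chi(t)$ converges exponentially. This proves (ii).\qed

\section{Conclusions}\label{sec:concl}

We have shown that a rotating layer of conducting fluid, supplied only with heat, can
amplify a weak magnetic field and then maintain it in a stable cycle of polarity
reversals. Keeping the slow imbalance of the rolls on the centre manifold explains both
saturation and stability. The field makes the imbalance oscillate, and for
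$\re(\kappa J_*)>0$ this oscillation limits its growth. The inequality $I_*<0$ means
that, on average, the field favours the weaker family of rolls, and so protects the
flow on which it depends.

The theorem has limits. The magnetic Prandtl number grows like $\Ta^{1/6}$, whereas it
is small in planetary cores. At fixed $\Pm$ the mean temperature and the mean flow are
no longer fast, and our estimates do not cover that case. Stability is proved only for
perturbations with the horizontal period of the cell, and only in case (V). For
conducting plates our branch is subcritical, so a stable dynamo would have to be sought
at larger amplitude. Finally, our reversals are regular, as in the solar cycle. We do
not address irregular reversals like those of the Earth, or spherical geometry.

\end{document}
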